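# Smooth sphere maps with almost linear growth of periodic points: a counterexample to the Shub–Sullivan conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $m\ge12$ and every $d$ with $|d|\ge2$, we construct a $C^\infty$ map of $S^m$ of degree $d$ with two fixed points and exactly one periodic orbit of each period $k\ge2$. This disproves the growth rate inequality proposed by Shub and Sullivan in 1974.

## 1. Introduction

Let $f$ be a $C^1$ self-map of a closed manifold. Shub and Sullivan [17] proved that if a fixed point is isolated for all iterates, then its index under $f^n$ is bounded in $n$. Hence unbounded Lefschetz numbers $L(f^n)$ force infinitely many periodic points. They asked (see also [16, Problem 4]) whether

$$\limsup_{n\to\infty}\frac1n\log\#\operatorname{Fix}(f^n)\ \ge\ \limsup_{n\to\infty}\frac1n\log|L(f^n)|.\tag{1}$$

This is known as the Shub–Sullivan conjecture, or Shub's growth rate inequality. For a map of $S^m$ of degree $d$, we have $L(f^n)=1+(-1)^md^n$, so (1) predicts growth at rate at least $\log|d|$.

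**Previous results.** The best general lower bound is linear and is due to Babenko and Bogatyi [1]. Exponential growth is known under extra hypotheses:

- for maps of $S^2$ preserving latitudes (Pugh–Shub [14]) or longitudes (Graff–Misiurewicz–Nowak-Przygodzki [7], who also study the conjecture on $S^m$);
- more generally, for $C^1$ surface maps with isolated periodic points that preserve a singular foliation (Hernández-Corbato, Moreno-Becerra and Sánchez-Gabites [8], November 2026);
- for expanding Thurston maps (Li [11]) and, with one type of exception, for Thurston maps with non-hyperbolic orbifold [9];
- for certain maps of $S^m$ with a completely invariant sphere of codimension two (Barge–Hernández-Corbato [2]).

In the other direction, (1) fails for continuous maps [17]. On simply connected manifolds of dimension at least three, Graff and Jezierski [6] found in every homotopy class $C^1$ maps with few periodic points up to a prescribed period $r$. Their map depends on $r$, so it does not decide (1). The recent $C^1$ counterexample to the entropy conjecture [13] does not decide it either, because its Lefschetz numbers vanish. To my knowledge, no $C^1$ counterexample to (1) was known on any manifold.

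Throughout, *smooth* means $C^\infty$ and *period* means least period.

**Theorem.** *Let $m\ge12$ and $|d|\ge2$. There is a smooth map $f:S^m\to S^m$ of degree $d$ with exactly two fixed points and exactly one periodic orbit of each period $k\ge2$. Thus*
$$\#\operatorname{Fix}(f^n)=1+\sum_{k\mid n}k\ \le\ 1+n(1+\log n),$$
*and the two sides of (1) are $0$ and $\log|d|$.*

The count is nearly optimal. Consider any $C^1$ map of $S^m$ of degree $d$ whose iterates have finitely many fixed points. By [17] and the Lefschetz formula, it has a fixed point, and an orbit of period $\ell$ for every large prime $\ell$. So $\#\operatorname{Fix}(f^\ell)\ge\ell+1$, whereas our map has $\ell+2$.

Our maps are non-invertible and not analytic. The dimensions $2\le m\le11$, including the much-studied case of $S^2$, are not settled here.

**The idea.** We make many periodic words share one periodic orbit. Similarly, Li [11] counts periodic points by matching them with tiles, which are coded by words in $d$ letters. The count is weighted because many tiles can share one periodic point: a periodic critical point collects exponentially many. By [17], a single orbit of a smooth map can carry only bounded index, so we use a new orbit for each period.

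We start with a horseshoe, where periodic words and periodic points correspond exactly, and deform it in stages. At stage $k$, a period doubling detaches all orbits of period $k$, and we merge them into one degenerate orbit. A recoding argument lets all stages use the same finitely many deformations, up to arbitrarily small corrections. This is what gives $C^\infty$ regularity. Finally, we make the deformation parameter a slow variable whose drift destroys every other periodic point.

We use Conley's continuation of isolated invariant sets [5], Krieger's markers and embedding theorem [10], and the commutator trick of Ben-Or and Cleve [3]. Commutator tricks for cellular automata appear in Salo's work [15]. Realizing shift automorphisms by loops of maps goes back to Blanchard, Devaney and Keen [4].

## 2. Tubes and the main proposition

An *orbit* of a map $h$ is a bi-infinite sequence with $\xi_{j+1}=h(\xi_j)$. Write $\operatorname{Inv}(U)$ for the union of the orbits contained in $U$. A compact set $\Gamma$ is *isolated* if $\Gamma=\operatorname{Inv}(U)$ for some neighbourhood $U$ of $\Gamma$.

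Let $(h_s)_{s\in J}$ be a path of maps of $\mathbb R^n$, with $J$ a compact interval. A *tube* over $J$ is an isolated set $\Gamma$ of the map $(\xi,s)\mapsto(h_s\xi,s)$ on $\mathbb R^n\times J$. Its slices are denoted by $\Gamma(s)$. We use the following elementary facts.

- Tubes over adjacent intervals with the same slice at the common endpoint concatenate to a tube. The union of two disjoint tubes over the same interval is a tube.
- Finitely many hyperbolic periodic orbits varying continuously form a tube. The multiplier $0$ is allowed.
- If two maps agree near an isolated set, that set gives a constant tube along the straight segment between the maps. We call such a segment a *switch*.

Fix $d$ and put $D=|d|$.

**Proposition 1.** *There are a smooth family $h_s:\mathbb R^{10}\to\mathbb R^{10}$, $s\in\mathbb R$, constant for $s\le0$ and for $s\ge1$, a coordinate function $y$, numbers*
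$$0=a_0<a_1<a_1'<b_1<b_1'<a_2<a_2'<b_2<\cdots\longrightarrow1,$$
*and tubes $\Gamma_k$ over $[a_{k-1},a_k']$ and $\Delta_k$ over $[a_k,b_k']$, for $k\ge1$, with bounded union $W^+$, such that the following hold.*

**(P0)** *On $\mathbb R^3\times\mathbb R^7$ we have $h_s(\alpha,\omega)=(G(\alpha),0)+O(1)$ uniformly in $s$. Here $|G(\alpha)|\ge2|\alpha|-O(1)$, and the proper map $G$ has degree $d$.*

**(P1)** *Every bounded orbit of $h_0$ lies in $\Gamma_1(0)$.*

**(P2)** *Over $[a_k,b_k']$, we have $y=0$ on $\Delta_k$ and $|y|=1$ on $\Gamma_{k+1}$.*

**(P3)** *Let $s\in[a_k,a_k']$. On $\Gamma_k(s)$ we have $|y|\le|y\circ h_s|\le1$, and the first inequality is strict where $0<|y|<1$. Moreover,*
$$\Gamma_{k+1}(s)=\Gamma_k(s)\cap\{|y|=1\},\qquad\Delta_k(s)=\operatorname{Inv}\big(\Gamma_k(s)\cap\{y=0\}\big).$$

**(P4)** *$\Delta_k(b_k)$ is a single periodic orbit, of period $k$.*

**(P5)** *If $(\xi,1)\in\overline{W^+}$, then $\xi$ is not periodic for $h_1$.*

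For $s>0$, nothing is claimed about periodic points outside the tubes. Sections 3 and 4 prove the proposition. Sections 5 and 6 deduce the theorem from it.

## 3. Symbolic preparations

Let $\sigma$ denote the shift. We abbreviate "subshift of finite type" to SFT. Put
$$B_0=\{1,\dots,4D\}\times\{0,1\}\times\{-1,0,1\}.$$
The three entries of a letter $a\in B_0$ are its *data*, its *clock*, and its *instruction* $\epsilon(a)$.

Choose a prime $q\ge48D$ and let $B=\{0,\dots,q-1\}=\mathbb F_q$. Regard $B_0$ as a subset of $B$, and fix an injection $\langle\cdot,\cdot\rangle:B_0\times\{\pm1\}\to B$. Identify $A=B^5$ with $\{0,\dots,q^5-1\}$ by base $q$ expansion, so that $b\in B$ corresponds to $(b,0,0,0,0)$.

A word is *cube-free* if it has no subword $www$ with $w$ nonempty. A sequence is *$k$-aperiodic* if, for each $1\le\ell\le k$, every subword of length $2\ell$ contains a cube-free subword of length $\ell$. A subshift is $k$-aperiodic if all its points are. If a letter-by-letter image of a sequence is $k$-aperiodic, then so is the sequence.

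We use two classical results.

- The Thue–Morse sequence $t_0t_1\ldots\in\{0,1\}^{\mathbb N}$ is cube-free.
- *Krieger's embedding theorem* ([10]; [12, §10.1]). A subshift embeds in a mixing SFT if it has strictly smaller entropy and, for every $n$, has at most as many points of period $n$.

**Lemma 2.** *There are SFTs $Y_k\subset B^{\mathbb Z}$ and $X_k\subset B_0^{\mathbb Z}$, with $Y_1=\{0,\dots,D-1\}^{\mathbb Z}$, such that:*

(a) *$X_k$ is conjugate to $Y_k$, and the clock sequence of each point of $X_k$ is $k$-aperiodic.*

(b) *The set $C_k$ of points of $X_k$ with no instruction $0$ is a nonempty finite union of orbits of period $k$. On each of them the instruction $-1$ occurs once per period. After the data are erased, these orbits all coincide.*

(c) *$Y_{k+1}$ consists of the sequences $(\langle x_j,y_j\rangle)_j$ with $x\in X_k$, $y_j=\pm1$, and*
$$y_{j+1}=\epsilon(x_j)y_j+1-\epsilon(x_j)^2.\tag{2}$$

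*In particular, $X_k$ and $Y_{k+1}$ are $k$-aperiodic.*

*Proof.* We maintain the following inductive hypotheses.

- $Y_k$ is a bounded-to-one extension of $Y_1$.
- Exactly one periodic orbit of $Y_k$ lies over each periodic orbit of $Y_1$. Its period is at least $k$, and it equals the original period whenever that is at least $k$.

Then $Y_k$ has entropy $\log D$ and at most $nD^n$ points of period $n$. The full $4D$-shift has at least $(4D)^n/2\ge nD^n$ such points. So $Y_k$ embeds in it. This embedding supplies the data sequence.

Since $Y_k$ has no period below $k$, it is covered by finitely many clopen sets $U_i$, each disjoint from its first $k-1$ shifts. Following Krieger, put $M_1=U_1$ and
$$M_{i+1}=M_i\cup\Big(U_{i+1}\setminus\bigcup_{|j|<k}\sigma^jM_i\Big).$$
Every orbit visits the last of these sets, with gaps between $k$ and $2k-1$. Call the visits *markers*.

Define the clock at position $j$ to be $t_i$, where $j-i$ is the last marker at or before $j$. For $\ell\le k$, every window of length $2\ell$ then contains a Thue–Morse subword of length $\ell$.

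Define the instruction at $j$ to be $0$ if the data at $j$ and $j+k$ differ. Otherwise let it be $-1$ at a marker and $1$ elsewhere. Let $X_k$ be the image of $Y_k$ under these three sequences. This gives (a).

A point has no instruction $0$ exactly when it has period $k$. Such points exist, and they have exactly one marker per period. This gives (b).

Define $Y_{k+1}$ by (c). In (2), the instruction $0$ resets $y$ to $1$, the instruction $1$ keeps $y$, and the instruction $-1$ reverses it. Hence each $x$ has one or two lifts. A periodic orbit outside $C_k$ has a unique lift, of the same period. An orbit in $C_k$ lifts to a single orbit of period $2k$. The inductive hypotheses follow. ∎

Call an automorphism of $A^{\mathbb Z}$ *elementary* if both it and its inverse are given by local rules on the coordinates $-1,0,1$. There are only finitely many elementary automorphisms.

**Lemma 3.** *Let $Y,X\subset B^{\mathbb Z}$ be conjugate $k$-aperiodic subshifts. Some finite sequence of elementary automorphisms carries $Y$ to $X$ through $k$-aperiodic subshifts of $A^{\mathbb Z}$.*

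*Proof.* Write a point of $A^{\mathbb Z}$ as five tracks $(x,\tilde x,r^1,r^2,r^3)$. For a sliding block map $P:B^{\mathbb Z}\to B^{\mathbb Z}$ and $i\ne j$, let $T_{ij}(P)$ add the coordinatewise product $P(x)r^j$ to $r^i$.

Consider those $P$ for which every $T_{ij}(P)$ is a product of elementary automorphisms, each of which fixes or shifts the track $x$. This class contains the constants and the identity map, and is closed under sums. It is closed under $P\mapsto P\circ\sigma^{\pm1}$, by conjugating with the shift of the track $x$. It is also closed under products, because
$$[T_{il}(P),T_{lj}(P')]=T_{ij}(PP')\qquad(i,j,l\text{ distinct}).$$
Every local rule over $\mathbb F_q$ is a polynomial, so the class contains every $P$.

When the $r$-tracks are zero, we can therefore add $P(x)$ to $\tilde x$. Add $1$ to $r^2$, apply $T_{12}(P)$, add $r^1$ to $\tilde x$, and undo the first two steps. The same works with $x$ and $\tilde x$ exchanged.

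A conjugacy $\psi:Y\to X$ and its inverse extend to sliding block maps of $B^{\mathbb Z}$. So on the first two tracks we can perform
$$(x,0)\mapsto(x,\psi x)\mapsto(0,\psi x)\mapsto(\psi x,0).$$
At every intermediate step, some track is a shift of $x$ or of $\psi x$. ∎

## 4. Proof of Proposition 1

### 4.1. The rest map

Put $\lambda=10q^5$ and $Z(x)=\sum_{i\ge0}\lambda^{-i}x_i$ for $x\in A^{\mathbb Z}$. Then $|Z(x)-x_0|<1/10$. Fix a compactly supported smooth function $E$ with $E(z)=\lambda(z-a)$ whenever $a\in A$ and $|z-a|\le1/4$. Thus $E(Z(x))=Z(\sigma x)$.

We extend each function of finitely many letters or signs to a compactly supported smooth function of real variables, constant within distance $1/4$ of each original argument. For example, $\epsilon(Z(x))=\epsilon(x_0)$. The extension of the identity of $A$ is denoted by $\operatorname{dg}$.

We repeatedly use the following fact: for a bounded sequence $(c_j)$, the recurrence $w_{j+1}=\lambda(w_j-c_j)$ has exactly one bounded solution, namely
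$$w_j=\sum_{i\ge0}\lambda^{-i}c_{j+i}.\tag{3}$$

Take coordinates $(z,p,\tilde z,\tilde p,y,\zeta,u)$ on $\mathbb R^8$, with $\zeta\in\mathbb C$. The pairs $(z,p)$ and $(\tilde z,\tilde p)$ are the two *tapes*. A prime denotes the value at the next step. The *rest map* $H_*$ is
$$z'=E(z),\quad p'=\operatorname{dg}(z),\quad\tilde z'=\lambda\tilde z,\quad\tilde p'=y'=\zeta'=0,\quad u'=\operatorname{sgn}(d)\lambda u.$$
Let $\tilde H_*$ be the same map with the tapes exchanged. For an SFT $X\subset A^{\mathbb Z}$, put
$$[X]=\{(Z(x),x_{-1},0,\dots,0):x\in X\}.$$

This set is isolated for $H_*$. Indeed, an orbit close to it has digits $x_j=\operatorname{dg}(z_j)\in A$ whose blocks of a given length all occur in $X$. Since $X$ has finite type, $x\in X$. By (3), $z_j=Z(\sigma^jx)$. Also $p_j=x_{j-1}$, and the remaining coordinates vanish by boundedness.

We now build finitely many loops of maps based at $H_*$. We display only the equations that change. All concatenations are parametrized smoothly, with pauses at the junctions and at the ends.

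### 4.2. Recoding loops

Let $\varphi$ be elementary, with local rule $\Phi$, and put $c=\Phi(p,z,E(z))$. Starting from $H_*$, follow the *copying path*
$$\tilde z'=\lambda(\tilde z-tc),\qquad\tilde p'=tc,\qquad0\le t\le1.\tag{4}$$
The first tape is unaffected. By (3), $[X]$ continues as the tube on which
$$(z,p,\tilde z,\tilde p)=\big(Z(x),\,x_{-1},\,tZ(\varphi x),\,t(\varphi x)_{-1}\big),\qquad x\in X.$$

There is a symmetric copying path that starts from $\tilde H_*$, has $\varphi X$ on the second tape, and uses $\varphi^{-1}$. At $t=1$ the two paths have the same slice. Their maps agree near this slice, because functions of letters are locally constant there.

Follow the first path, switch, and follow the second path backwards. We arrive at $\tilde H_*$ with $\varphi X$ on the second tape. Repeat the procedure with the identity automorphism and the tapes exchanged, which returns us to $H_*$.

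The resulting loop depends only on $\varphi$. For every SFT $X$, it carries a tube from $[X]$ to $[\varphi X]$.

### 4.3. The doubling loop

This loop carries $[X_k]$ to $[Y_{k+1}]$. On the way it detaches and merges the orbits of $C_k$. It has three parts.

**Part 1: detaching.** Choose a smooth odd function $T:\mathbb R\to[-1,1]$ with $T(y)=2y$ near $0$, with $T(y)>y$ on $(0,1)$, and with $T(y)=1$ for $y\ge3/4$. From $H_*$, follow
$$y'=t\big(\epsilon(z)T(y)+1-\epsilon(z)^2\big),\qquad0\le t\le1.$$
Call the final map $H_\bullet$. The bounded orbits whose first tape codes a point of $X_k$ form a tube, since $|y|\le1$ holds automatically on them. Its initial slice is $[X_k]$. Call its final slice $\Lambda_k$.

On $\Lambda_k$ we have $|y|\le|y'|\le1$, with the first inequality strict if $0<|y|<1$. The set
$$\Lambda_k^0=\operatorname{Inv}(\Lambda_k\cap\{y=0\})$$
equals $[C_k]$, and consists of hyperbolic orbits of period $k$.

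The set $\Lambda_k^1=\Lambda_k\cap\{|y|=1\}$ consists of the points with $(z,p,y)=(Z(x),x_{-1},y_0)$ and other coordinates zero, where $x\in X_k$ and $(y_j)$ is a $\pm1$ solution of (2). To see this, note that if $x$ has an instruction $0$ at a negative time, then both descriptions determine the same $y_0$. Otherwise both allow either sign. The set $\Lambda_k^1$ is isolated because $T$ is constant near $\pm1$.

**Part 2: merging.** We describe a path from $H_\bullet$ along which $\Lambda_k^0$ continues, inside $\{y=0\}$, to a single orbit.

Let $\pi:B_0\to B_0$ replace the data entry by $1$. Let $\mu(a)=1$ if $\epsilon(a)=-1$, and $\mu(a)=0$ otherwise. In each orbit of $C_k$, take the point $x^i$ with $\mu(x^i_0)=1$. The numbers $r_i=Z(x^i)$ are real and distinct.

First follow $\tilde z'=\lambda(\tilde z-t\pi(z))$ for $0\le t\le1$, and switch to
$$\tilde z'=E(\tilde z),\qquad y'=2\epsilon(\tilde z)y.$$
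By Lemma 2(b), $\tilde z$ now runs through one and the same repelling $k$-cycle of $E$ on all our orbits. From now on $\mu$ means $\mu(\tilde z)$. It equals $1$ once per cycle and $0$ otherwise.

Next follow $\zeta'=t(\zeta+\mu\cdot(z-\zeta))$ for $0\le t\le1$. So far our orbits have varied continuously and remained hyperbolic. At the end, $\zeta\equiv r_i$ on the $i$-th orbit.

For smooth $V:\mathbb R\times\mathbb C\to\mathbb C$, define $H[V]$ by changing two equations of the current map to
$$\zeta'=\zeta+\mu V(z,\zeta),\qquad z'=E\big((1-\mu)z+\mu\operatorname{Re}\zeta'\big).$$
The current map agrees with $H[z-\zeta]$ near our orbits. Switch to $H[z-\zeta]$.

Consider a bounded orbit of $H[V]$ with $\tilde z$ near the $k$-cycle. Then $\tilde z$ lies on the cycle, and $y=u=\tilde p=0$. The coordinate $\zeta$ is updated once every $k$ steps, and its values determine $z$ and $p$. These successive values form an orbit of the planar map
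$$\zeta\longmapsto\zeta+V\big(E^k(\operatorname{Re}\zeta),\zeta\big).\tag{5}$$
Conversely, every bounded orbit of (5) arises in this way. So a tube for a path of maps (5) gives a tube for the corresponding maps $H[V]$, and each fixed point gives one orbit of period $k$.

Let $\tau>0$ be small. We deform $V$ in four steps.

1. Take $V=\nu(z-\zeta)$, with $\nu$ decreasing linearly from $1$ to $\tau$. Each $r_i$ is a fixed point of (5) with multipliers $1+\nu(\lambda^k-1)$ and $1-\nu$, so it is hyperbolic.

2. Pass linearly to $V=\tau U(\zeta)$, where $U(\zeta)=E^k(\operatorname{Re}\zeta)-\zeta$. This does not change (5).

3. Define
$$\Psi_t(\zeta)=\operatorname{Im}\int_0^\zeta\prod_i(w-tr_i)\,dw.$$
Both $U$ and $\nabla\Psi_1$ vanish at each $r_i$ with negative Jacobian determinant. For $\nabla\Psi_1$, this holds because $\Psi_1$ is harmonic and the roots are simple. Real $2\times2$ matrices of negative determinant form a connected set. Hence there is a smooth path of vector fields from $U$ to $\nabla\Psi_1$ that all vanish at each $r_i$ with negative determinant: correct the linear interpolation near each $r_i$ by a bump function times a linear map. Let $V$ be $\tau$ times this path. For small $\tau$, the $r_i$ remain hyperbolic fixed points of (5).

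4. Take $V=\tau\nabla\Psi_t$, with $t$ decreasing from $1$ to $0$.

In step 4, the critical points $tr_i$ form a tube. Indeed, for small $\tau$, Taylor's formula gives
$$\Psi_t(\zeta+\tau\nabla\Psi_t(\zeta))\ge\Psi_t(\zeta)+\tfrac\tau2|\nabla\Psi_t(\zeta)|^2\qquad(|\zeta|\le\lambda,\ 0\le t\le1).$$
Along an orbit in this disc, $\Psi_t$ is therefore nondecreasing, and $\nabla\Psi_t\to0$ in both time directions. All critical values of $\Psi_t$ are $0$, because the $r_i$ are real. So $\Psi_t$ is constant on the orbit, and the orbit is a critical point.

At $t=0$ the only critical point is $0$. Thus $\Lambda_k^0$ has been continued to a single orbit of period $k$.

To leave $\Lambda_k^1$ undisturbed, replace each map $H$ of this path by $\chi(y)H+(1-\chi(y))H_\bullet$. Here $\chi$ is smooth, equals $1$ near $0$, and vanishes for $|y|\ge1/2$. Run the path to its end, pause, and run it backwards to $H_\bullet$. The set $\Lambda_k^1$ gives a constant tube throughout.

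**Part 3: recording $y$.** From $H_\bullet$, follow (4) with $c=\langle z,y\rangle$. This continues $\Lambda_k^1$ and writes the corresponding point of $Y_{k+1}$ on the second tape.

There is also a path from $\tilde H_*$, with $Y_{k+1}$ on the second tape, given by
$$z'=\lambda(z-ta),\qquad p'=ta,\qquad y'=t\big(\epsilon(a)b+1-\epsilon(a)^2\big),$$
where $\langle a,b\rangle$ is the letter read from $\tilde z$. By (3) it carries a tube. At $t=1$ the two paths have the same slice, and their maps agree near it. As in §4.2, we switch, follow the second path backwards, and move the contents of the second tape to the first. We arrive at $H_*$ with slice $[Y_{k+1}]$.

**Dependence on $k$.** The maps in the doubling loop depend on $k$ only in steps 2–4 of Part 2, where $V$ carries the factor $\tau$. So setting $\tau=0$ gives *one loop, independent of $k$*, which we call the model doubling loop. For each fixed $k$, the actual loop converges to the model as $\tau\to0$. The convergence is $C^\infty$ on compact sets, jointly in the point and the loop parameter.

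### 4.4. The initial map

Choose a smooth $g:\mathbb C\to\mathbb C$ such that

- $g(w)=\lambda(w-a)$ on the discs $|w-a|\le1/4$, for $a=0,\dots,D-1$;
- $|g(w)|\ge2\max(|w|,D)$ outside these discs.

For example, take $g=e^{\psi}\prod_a(w-a)$, with the smooth function $\psi$ prescribed near the discs and $\operatorname{Re}\psi$ large elsewhere. Counting preimages of $0$ shows that $g$ has degree $D$. If $d<0$, replace $g$ by $\bar g$.

Define $H_0$ from $H_*$ by putting $z'+iu'=g(z+iu)$. Points outside the discs escape under $g$. So the union of the bounded orbits of $H_0$ is $[Y_1]$, and $H_0=H_*$ near this set.

All the tubes constructed above lie in one cube, independently of $k$ and $\tau$. For the maps $H[V]$, this uses the boundedness of $E$. Fix a compactly supported cutoff $\chi_0$ equal to $1$ near the cube, and replace every map $H$ above by $\chi_0H+(1-\chi_0)H_0$. We keep the same names. The tubes are unaffected.

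### 4.5. Assembling the family

Parametrize the following infinite path $H_s$ by $s\in[0,1)$. Begin with the switch from $H_0$ to $H_*$. Then, for $k=1,2,\dots$, perform *stage $k$*:

- run the recoding loops that carry $[Y_k]$ to $[X_k]$ through $(k-1)$-aperiodic SFTs, as provided by Lemma 3;
- run the doubling loop, with a constant $\tau=\tau_k$.

Put $H_s=H_0$ for $s\le0$. Let $[a_k,a_k']$ be the pause between Parts 1 and 2 of the $k$-th doubling loop. Let $[b_k,b_k']$ be the pause at the far end of its merging path.

Let $\Delta_k$ be the tube that continues $\Lambda_k^0$. Let $\Gamma_k$ be the tube that ends at $\Lambda_k$. It starts at $[Y_1]$ if $k=1$, and at $\Lambda_{k-1}^1$ otherwise. Properties (P1)–(P4) hold by construction. However, $H_s$ does not converge as $s\to1$. We correct this with two more coordinates.

Write $H_s=\gamma(s)+\mathcal P_s$, where $\gamma$ follows the same recoding loops but uses the model doubling loop. Before stage 1, put $\gamma=H_*$. Choose $\tau_k$ so small that on stage $k$ the $C^k$ norm of $\mathcal P$, in all variables including $s$, is at most $2^{-k}$. Then $\mathcal P$ extends smoothly by $0$ to $s\ge1$.

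The path $\gamma$ uses only finitely many loops. Therefore
$$\gamma(s)=H^{\beta(s)}$$
for a smooth family $(H^\beta)_{\beta\in\mathbb R^2}$ and a smooth curve $\beta(s)$ in the open unit disc, constant for $s\le0$. To construct them, assign disjoint closed rectangles in the disc to the loops. In each rectangle, let $H^\beta$ run through its loop along the horizontal midline, and interpolate convexly to $H_*$ near the top and bottom. Put $H^\beta=H_*$ elsewhere. The curve crosses the required midlines, and travels between them during the pauses at $H_*$.

Choose a smooth $\kappa:\mathbb R\to[0,1]$ that equals $1$ for $s\le0$ and is positive exactly for $s<1$. Make it decay so fast that $\kappa(s)\beta(s)$ also extends smoothly by $0$ to $s\ge1$. A locally finite sum of bump functions with rapidly decreasing coefficients achieves this. Let $\iota:\mathbb R^2\to\mathbb R^2$ be smooth, bounded, and equal to the identity on the unit disc. On $\mathbb R^8\times\mathbb R^2$, define
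$$h_s(\xi,\beta)=\Big(H^\beta(\xi)+\mathcal P_s(\xi),\ (1-\kappa(s))\iota(\beta)+\kappa(s)\beta(s)\Big).$$
This family is smooth for all $s\in\mathbb R$.

For $s<1$, an orbit whose $\beta$-coordinate stays in the unit disc has $\beta\equiv\beta(s)$, because the difference is contracted by $1-\kappa(s)$ at each step. So our tubes, placed at $\beta=\beta(s)$, are tubes for $h_s$, and (P1)–(P4) persist. Property (P0) holds with $G(z+iu,\tilde z)=(g(z+iu),\lambda\tilde z)$.

It remains to prove (P5). On each orbit in a tube with $s\ge a_k$, one of $z,\tilde z$ takes the values $Z(\sigma^jx)$ for a $k$-aperiodic sequence $x$. During copying, this is the tape being copied. During Part 1 it is $z$. During merging it is $z$ at first and then $\tilde z$, which retains the clock.

Let $(\xi,1)\in\overline{W^+}$. By compactness and continuity, one of $z,\tilde z$ takes the values $Z(\sigma^jx)$, $j\ge0$, along the forward $h_1$-trajectory of $\xi$, where $x$ is $k$-aperiodic for every $k$. If $\xi$ had period $n$, then $x_0x_1\ldots$ would have no cube-free subword of length $3n$. This is a contradiction. ∎

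## 5. Removing all other periodic points

Put $\theta(v)=v^2/(1+v^2)$. The function $v+\theta(v)$ is strictly increasing and vanishes at $0$. From now on $\xi\in\mathbb R^{10}$.

**Proposition 4.** *There are smooth functions $\phi(\xi,s)=s+O(1)$ and $\eta(s,v)\ge0$, with $\eta=1$ outside a compact set, such that the map $F$ of $\mathbb R^{12}$ given by*
$$\xi'=h_s(\xi),\qquad v'=v+\theta(v)+\phi(\xi,s),\qquad s'=s+\eta(s,v')\,v'\tag{6}$$
*has exactly the periodic orbits $\Delta_k(b_k)\times\{s=b_k\}\times\{v=0\}$, $k\ge1$.*

*Proof.* By (P0), some closed ball $K$ contains every periodic sequence satisfying $\xi_{j+1}=h_{s_j}(\xi_j)$, whatever the $s_j$. Put $\Omega=K\times[-2,1)$. Extend $\Gamma_1$, and with it $W^+$, as a constant over $s\le0$. Below, $\operatorname{Inv}$ refers to the map $(\xi,s)\mapsto(h_s\xi,s)$.

**Step 1: neighbourhoods.** Let $W$ be the union of the sets $\Gamma_k\cap\{s\le a_k\}$ and $\Delta_k\cap\{s\le b_k\}$. It is closed in $\{s<1\}$.

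Each slice $W(s_0)$ is the slice of a tube contained in $W^+$ and defined on an interval *around* $s_0$. By (P2) and (P3), this tube is either some $\Gamma_k$ or the disjoint union $\Gamma_{k+1}\cup\Delta_k$. Hence there are an open set $U\supset W(s_0)$ and an interval $J$ around $s_0$ with $\operatorname{Inv}(U\times J)\subset W^+$. After shrinking $J$, we also have $W(s)\subset U$ for $s\in J$.

Put $b_k''=(b_k+b_k')/2$. Using a locally finite cover by such intervals, together with (P1), choose a neighbourhood $N$ of $W\cup\{s\le-2\}$, closed in $\{s<1\}$, so thin that

- $\Sigma:=\operatorname{Inv}(N\cap\Omega)\subset W^+$;
- $N\cap\Delta_k\subset\{s<b_k''\}$ for every $k$;
- every limit point of $N$ on $\{s=1\}$ belongs to $\overline{W^+}$.

Choose an open set $O$ with $W\cup\{s\le-2\}\subset O\subset N$, whose closure in $\{s<1\}$ lies in the interior of $N$. Put
$$Q_k=\{|y|\le\tfrac12,\ b_k\le s\le b_k'\},\qquad O_-=O\setminus\bigcup_kQ_k.$$
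The set $O_-$ is open. By (P2), it contains each $\Gamma_k\cap\{s\le a_k\}$.

By (P3), every point of $\Sigma\setminus O_-$ satisfies $a_k<s<b_k''$ and $|y|<1$ for some $k$. By compactness, there are $c_k\in(0,1)$ such that the sets
$$R_k=\{a_k<s<b_k'',\ |y|<c_k\}$$
cover $\Sigma\setminus O_-$. Thus every $(\xi,s)\in\Sigma$ has the following two properties. The second follows from (P2), (P3) and the choice of $N$.

(i) $(\xi,s)\in O_-\cup\bigcup_kR_k$.

(ii) For every $k$: if $a_k\le s\le b_k'$ and $|y(h_s\xi)|\le c_k$, then $|y(\xi)|<c_k$ and $s<b_k''$.

Both are open conditions in $\Omega$. We also have
$$\operatorname{Inv}(N\cap\Omega\cap\overline{R_k})\ \subset\ \Delta_k\ \subset\ U_k:=\{|y|<\tfrac12\}\cap\big(O\cup\{s>b_k\}\big).\tag{7}$$
For $s>a_k'$, the first inclusion follows from (P2). For $s\le a_k'$, property (P3) shows that along such an orbit $|y|$ is nondecreasing, with limit at most $c_k$. At an accumulation point, $|y|=|y\circ h_s|$. Hence the limit is $0$, so $y\equiv0$ on the orbit.

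**Step 2: choice of $\phi$.** Take a bounded smooth $\phi_+\ge0$ that is positive exactly outside $\overline{O_-}$. By compactness over each closed $s$-interval, there is a nonincreasing function $\delta:[-2,1)\to(0,1]$ with $\phi_+>2\delta(s)$ on $\Omega\setminus N$.

Take a bounded smooth $\phi_-\ge0$ that is positive exactly on $O_-$. Multiplying it by a small smooth function of $s$, positive for $s<1$, we can arrange $\phi_-\le\theta(\delta(s))$ on $\Omega$.

Let $\phi_0(s)$ be smooth and zero on $[-2,2]$, with $s\phi_0(s)\ge0$ everywhere and $\phi_0(s)=s$ for large $|s|$. Set $\phi=\phi_+-\phi_-+\phi_0$. Then $\phi$ is negative on $O_-$, zero on $\partial O_-$, and positive elsewhere. Moreover,
$$\phi\ge-\theta(\delta(s))\ \text{ on }\Omega,\qquad\phi>2\delta(s)\ \text{ on }\Omega\setminus N.\tag{8}$$

**Step 3: choice of $\eta$.** Let $\eta_0$ be positive and nonincreasing on $[-2,1)$, with $\eta_0(s)\le(1-s)/2$ and $\eta_0(b_k')<b_k'-b_k''$ for all $k$. A *slow cycle* is a periodic sequence $(\xi_j,s_j)$ in $N\cap\Omega$ with
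$$\xi_{j+1}=h_{s_j}(\xi_j),\qquad|s_{j+1}-s_j|\le\eta_0(s_j).$$
We can take $\eta_0$ so small that

(iii) every point of a slow cycle satisfies (i) and (ii), and every slow cycle contained in $R_k$ is contained in $U_k$.

To see this, fix a compact interval $J\subset[-2,1)$. Consecutive values of $1-s_j$ differ by a factor of at most $2$. So all steps into or out of a small neighbourhood of $J$ start in a compact interval $J'$, obtained by enlarging $J$ by a bounded amount on the scale $\log(1-s)$.

Suppose (iii) failed at a point with $s_0\in J$ for arbitrarily small values of $\sup_{J'}\eta_0$. Only finitely many $k$ are relevant. A diagonal limit of the offending cycles would be an orbit with constant $s$, lying in $N\cap\Omega$, or in $N\cap\Omega\cap\overline{R_k}$ for the second assertion. It would violate (i), (ii) or (7), because these conditions are open. This is impossible. A locally finite cover by intervals $J$ now imposes locally finitely many positive upper bounds on $\eta_0$, and these can all be met.

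Choose a smooth $\eta\ge0$ that is positive for $s\ne1$, equals $1$ outside a compact set, and satisfies $\eta(s,v)\le\eta_0(s)$ on $[-2,1)\times[-1,1]$.

**Step 4: the range of $s$.** Let $(\xi_j,s_j,v_j)$ be a periodic orbit of $F$, and put $\phi_j=\phi(\xi_j,s_j)$. By (6), $s_j-s_{j-1}$ is a nonnegative multiple of $v_j$.

Suppose that $\max s_j\ge1$. Recall that $\phi\ge0$ on $\{s\ge1\}$.

- If $s_j$ is not constant, choose $j$ with $s_{j-1}<s_j=\max s$. Then $v_j>0$. From that time on, $s$ stays at least $1$ and $v$ strictly increases. This contradicts periodicity.
- If $s_j$ is constant, then $v_j$ is nondecreasing, hence constant, and so $\phi_j=0$. Thus $s=1$ and $(\xi_j,1)\in\overline{W^+}$. This contradicts (P5).

So $s_j<1$ for all $j$, and $s_j-s_{j-1}$ has exactly the sign of $v_j$.

If $s_j$ is constant, then $v_j=\phi_j=0$ for all $j$. Otherwise, choose $j_0$ with $s_{j_0}=\min s<s_{j_0+1}$. Then $v_{j_0}\le0<v_{j_0+1}$, so $\phi_{j_0}>0$. The same argument at a maximum gives an index $j_1$ with $\phi_{j_1}<0$.

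Since $\phi<0$ on $\{s\le-2\}$, in both cases all the points $(\xi_j,s_j)$ lie in $\Omega$.

**Step 5: the orbit projects to a slow cycle.** Write $\delta_j=\delta(s_j)$.

If $v_j>\delta_j$, then (8) gives $v_{j+1}>v_j$. Also $s_{j+1}>s_j$, so $v_{j+1}>\delta_{j+1}$. Iterating contradicts periodicity. Hence $v_j\le\delta_j$ for all $j$.

If $v_{j+1}<-\delta_j$, then (8) gives $v_j+\theta(v_j)<-\delta_j+\theta(-\delta_j)$, so $v_j<-\delta_j$. Using (8) again, $v_j<v_{j+1}$. Also $s_{j-1}>s_j$, so $v_j<-\delta_{j-1}$. Iterating backwards contradicts periodicity. Hence $v_{j+1}\ge-\delta_j$ for all $j$.

If $v_{j+1}>0$, then $v_{j+1}\le\delta_{j+1}\le\delta_j$. If $v_j<0$, then $-v_j\le\delta_{j-1}\le\delta_j$. Therefore
$$\phi_j\le v_{j+1}-v_j\le2\delta_j.$$
By (8), $(\xi_j,s_j)\in N$. Since $|v_j|\le1$, this sequence is a slow cycle.

**Step 6: $s$ is constant.** Suppose not. Since $\phi_{j_0}>0$, condition (i) puts $(\xi_{j_0},s_{j_0})$ in some $R_k$. As $s_{j_0}$ is minimal, $s_j>a_k$ for all $j$.

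If $(\xi_j,s_j)\in R_k$, then $s_{j-1}\le b_k'$, because $\eta_0$ is nonincreasing and $\eta_0(b_k')<b_k'-b_k''$. Condition (ii) then gives $(\xi_{j-1},s_{j-1})\in R_k$. So the whole cycle lies in $R_k$, and by (iii) it lies in $U_k$.

Points of $R_k\cap U_k$ with $s\le b_k$ belong to $\overline{O_-}$, where $\phi\le0$. Hence $s_{j_0}>b_k$. The whole cycle therefore lies in $Q_k$, where $\phi\ge0$. This contradicts $\phi_{j_1}<0$.

**Step 7: conclusion.** We now know that $s$ is constant and $v_j=\phi_j=0$. By (i) and (7), the cycle lies in $\Delta_k\cap R_k$ for some $k$. On this set, $\phi$ is negative for $s<b_k$, zero for $s=b_k$, and positive for $s>b_k$. Hence $s=b_k$.

Conversely, $\phi$ vanishes on $\Delta_k(b_k)\times\{b_k\}$. By (6) and (P4), this set with $v=0$ is one periodic orbit of $F$, of period $k$. ∎

## 6. Proof of the theorem

Take the product of $F$ with the map $x\mapsto2x$ on $\mathbb R^{m-12}$, and still call it $F$. It has exactly one orbit of each period $k\ge1$.

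Up to a bounded error, the $(s,v)$-part of $F$ is $(2s+v,s+v)$. This linear map is symmetric, with eigenvalues $(3+\sqrt5)/2>2$ and $(3-\sqrt5)/2<1/2$. Together with (P0), this gives orthogonal coordinates $(\alpha,\omega)\in\mathbb R^{m-8}\times\mathbb C^4$ in which
$$F=(F_1,F_2)=(\hat G(\alpha),M\omega)+O(1).$$
Here $M$ is real-linear with $\|M\|<1/2$, and $\hat G$ has degree $d$ and satisfies $|\hat G(\alpha)|\ge2|\alpha|-O(1)$.

Choose $R$ such that $|F_2|\le\frac12\max(|\omega|,R)$. All periodic orbits of $F$ lie in $\{|\omega|\le R\}$. Take smooth functions $\chi$ and $\rho$ of $|\omega|$ as follows:

- $0\le\chi\le1$, with $\chi=0$ on $[0,R]$ and $\chi=1$ on $[2R,\infty)$;
- $\rho>0$, with $\rho=1/2$ on $[0,2R]$ and $\rho=2$ for large arguments.

Define
$$\tilde F=\big(F_1,\ (1-\chi)F_2+\chi\rho\,e^{i}\omega\big).$$

This map sends $\{|\omega|\le2R\}$ into $\{|\omega|\le R\}$, where it equals $F$. Along a trajectory that avoids $\{|\omega|\le2R\}$, $n$ steps multiply $\omega$ by a positive multiple of $e^{in}$. Since $\pi$ is irrational, such a trajectory is not periodic. So $\tilde F$ and $F$ have the same periodic orbits.

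We have $\tilde F=(\hat G(\alpha),2e^i\omega)+O(1)$. Hence $|\tilde F(x)|\ge2|x|-C$ for some $C>0$, and $\tilde F$ is proper of degree $d$.

Let $\psi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,C+1]$, and zero for large arguments. Then $c(x)=x/\psi(|x|)$, read as $\infty$ where $\psi=0$, defines a smooth self-map of $S^m=\mathbb R^m\cup\{\infty\}$ of degree one. Put
$$f=c\circ\tilde F,\qquad f(\infty)=\infty.$$

The map $f$ is constant near $\infty$, so it is smooth, and it has degree $d$. For $C<|x|<\infty$ we have $|f(x)|\ge|\tilde F(x)|>|x|$. Thus the finite periodic orbits of $f$ and of $\tilde F$ lie in $\{|x|\le C\}$, and they coincide.

The periodic orbits of $f$ are therefore the fixed point $\infty$ and exactly one further orbit of each period $k\ge1$. ∎
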